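\documentclass{amsart}
\usepackage{amssymb}
\newcommand\F{{\mathbb F}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Prob{{\mathbb P}}
\newcommand\Ex{{\mathbb E}}
\newcommand\cA{\mathcal A}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\one{\mathbf 1}
\newcommand\adj{\operatorname{adj}}
\newcommand\tr{\operatorname{tr}}
\newcommand\diag{\operatorname{diag}}
\newcommand\cbc{\operatorname{cbc}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\begin{document}
\title{Counting Cycles Determines Almost Every Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We prove that almost every finite simple graph is determined up to
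  isomorphism by its Bartholdi zeta function, which counts cycles by
  length and number of bumps. This was conjectured by Durfee and
  Martin. Equivalently, almost every graph, with adjacency matrix $A$
  and degree matrix $D$, is determined by the polynomial
  $$\det(xI+yD+A).$$
  In particular it is determined by the spectrum of the single matrix
  $A+\alpha D$, for any fixed transcendental $\alpha$.
\end{abstract}
\maketitle

\section{Introduction}
Consider a simple graph with $n$ vertices and $m$ edges, with adjacency
matrix $A$ and diagonal matrix of degrees $D$. It has $\tr A^\ell$
closed paths of length $\ell$, so counting closed paths by length
amounts to computing the spectrum of $A$. Van Dam and Haemers
suggested, and Haemers conjectured, that these numbers determine almost
every graph~\cite{vdh,haemers}. The conjecture is open. Koval and
Kwan~\cite{kk} proved that they determine exponentially many graphs.

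Bartholdi~\cite{bartholdi} refined the count by recording the
\emph{bumps} of a path, the places where it returns along the edge it
has just used. Extending Bass's formula~\cite{bass} for the Ihara zeta
function, he showed that the resulting zeta function satisfies
\begin{equation}\label{eq:zeta}
  \frac1{\zeta(u,t)}=\bigl(1-(1-u)^2t^2\bigr)^{m-n}
  \det\bigl(I-At+(1-u)(D-(1-u)I)t^2\bigr).
\end{equation}
For a regular graph the variable $u$ therefore adds no information.
Most graphs are far from regular, and Durfee and Martin~\cite{dm}
conjectured that almost all of them are determined by $\zeta$. We prove
this conjecture.

The closest earlier result is Xiang's recent theorem~\cite{xiang} that
almost every graph is determined by its spectrum together with that of
its complement; see also~\cite{wang,wz,xiang2}. The complement gives
access to all paths, closed or not. It typically provides a rational
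orthogonal matrix conjugating the two graphs to be compared, whose
denominators can then be studied. The zeta function involves closed
paths only, and provides no such matrix. It gives the plane curve
$\det(xI+yD+A)=0$, and a general plane curve of degree $n$ has
$2^{\Theta(n^2)}$ inequivalent symmetric determinantal representations
over $\mathbb C$, see~\cite{beauville}. We have to show that only one
comes from a graph.

We expand the determinant $p$-adically around the vertices whose degree
has a given residue modulo $p$. The second term of the expansion is a
linear function of weighted counts of common neighbours. For two graphs
with the same $\zeta$, these counts are thus related by an unknown
affine map. Using many primes at once, an entropy argument shows that
this forces the graphs to be close to each other, up to Seidel
switching. The remaining differences are then removed using the prime
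$2$ and two large primes.

Several tools are borrowed: exposure of vertices one at a
time~\cite{ctv}, conditioning on a few random variables to make the
others nearly independent~\cite{montanari,rt}, the use of iterated sums
to strengthen Lindsey's inequality~\cite{bourgain}, and the
Friedgut--Kalai--Naor theorem~\cite{fkn}.

\section{Main Result}
All graphs are simple, have vertex set $V=\{1,\dots,n\}$, and are
identified with their adjacency matrices.

\begin{defn}[Zeta Function]
  A \emph{cycle} is a closed path up to rotation; it is
  \emph{primitive} if it is not a proper power. Let $|\gamma|$ be the
  length of the cycle $\gamma$, and $\cbc(\gamma)$ the number of its
  oriented edges that are followed, in cyclic order, by their reverse.
  Then
  $$\zeta(u,t)=\prod_{\gamma\text{ primitive}}
  \bigl(1-u^{\cbc(\gamma)}t^{|\gamma|}\bigr)^{-1}.$$
  Two graphs on $V$ are \emph{mates} if they have the same zeta
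  function.
\end{defn}

\begin{thm}\label{thm:main}
  The proportion of graphs on $n$ vertices that have a non-isomorphic
  mate tends to $0$ as $n\to\infty$.
\end{thm}
Labelled and unlabelled graphs give the same statement, because there
are $(1+o(1))2^{\binom n2}/n!$ unlabelled graphs~\cite{hp}.

Put $\chi_A(x,y)=\det(xI+yD+A)$. The top-degree part of $\chi_A$ gives
the degree sequence, and the coefficient of $u^2t^2$ in $\zeta$ is the
number of edges. So by~\eqref{eq:zeta}, \emph{$A$ and $B$ are mates if
  and only if $\chi_A=\chi_B$.} Since $\chi_A$ has integer
coefficients, it is determined by $\chi_A(x,\alpha)$ when $\alpha$ is
transcendental. We obtain the analogue of Haemers's conjecture for
these matrices, which are multiples of those studied
in~\cite{nikiforov}:

\begin{cor}
  For every transcendental $\alpha$, almost all graphs are determined
  by the spectrum of $A+\alpha D$.
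\end{cor}

Section~\ref{sec:clusters} gives the $p$-adic expansion, and
Section~\ref{sec:matrices} shows that its second term loses little
information. In Section~\ref{sec:approx} we show that mates differ in
$o(n^2)$ places up to switching. Sections~\ref{sec:two}
and~\ref{sec:heavy} treat vertices at which few, respectively many,
edges change. The proof is assembled in Section~\ref{sec:proof}.

Probabilities refer to a uniformly random graph $A$, and ``a.a.s.''
means with probability tending to $1$. The degrees of $A$ are $d_u$,
and its \emph{Seidel matrix} $S$ has entries $1-2A_{uw}$ off the
diagonal and $0$ on it. Primes denote the objects attached to a second
graph $B$, and $\oplus$ is addition modulo $2$. We write $H$ and $I$
for entropy and mutual information, in bits, and $\psi$ for the binary
entropy function. The positive constants $c,C$ may change from line to
line. We often use \emph{Odlyzko's lemma}~\cite{odlyzko}: over any
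field, a linear system of rank $r$ is satisfied by at most a proportion
$2^{-r}$ of the $0/1$ vectors.

\section{Clusters}\label{sec:clusters}
We first show that the residues of the degrees behave as though they
were independent of the graph.

\begin{lem}\label{lem:deg}
  Fix $L\ge2$. Let $Y\subset V$, and let $\mathcal G$ be a graph on
  $V\setminus Y$ with all degrees at least $0.8n$. Condition on the
  entries of $A$ at all pairs that are not edges of $\mathcal G$. For
  large $n$, the vector $(d_u\bmod L)_{u\notin Y}$ takes no value with
  probability more than $3L^{|Y|-n}$.
\end{lem}
\begin{proof}
  By Fourier inversion the probability is at most $L^{|Y|-n}$ times
  $$\sum_{\xi\in(\Z/L)^{V\setminus Y}}\ \prod_{uw\in\mathcal G}
  |\cos(\pi(\xi_u+\xi_w)/L)|.$$
  Call $u$ exceptional if $\xi_u+\xi_w\ne0$ on at least $n/10$ of its
  edges. With $j$ exceptional vertices the product is at most
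  $e^{-cjn}$, so the terms with $j>n/10$ contribute $o(1)$. If
  $j\le n/10$, common neighbours show that $\xi$ takes a single value
  $\xi_0$ on the other vertices, and $2\xi_0=0$. There are at most
  $2(nL)^j$ such $\xi$, so the sum is at most $2+o(1)$.
\end{proof}

Suppose that for each $a\in(\Z/L)^V$ we have an event $\mathcal E(a)$
not involving the edges of such a graph $\mathcal G(a)$. Then
\begin{equation}\label{eq:indep}
  \Prob\bigl(\mathcal E(d\bmod L)\bigr)\le3L^{|Y|}\cdot
  L^{-n}\sum_a\Prob(\mathcal E(a)).
\end{equation}
Without any hypothesis, this holds with $L^n$ in place of $3L^{|Y|}$.
By~\eqref{eq:indep}, a.a.s.\ each residue class of degrees modulo $L$
has $(1+o(1))n/L$ vertices, and any two rows of $S$ have inner product
$o(n)$ on each class. We assume this for all moduli that we use.

\begin{defn}[Clusters]
  Let $p$ be a prime, $k\ge1$ and $i\in\Z$. The \emph{cluster} of
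  \emph{level} $k$ and residue $i$ is
  $U=\{u:d_u\equiv i\bmod p^k\}$. For $u\in V$ put
  $\ell_u=x+y(d_u-i)/p^k$. The \emph{colour} of $u\in U$ is
  $(d_u-i)/p^k\bmod p$. The \emph{distance} of $w\notin U$ is
  $e(w)=k-v_p(d_w-i)\ge1$. We let $M_U$ be the reduction modulo $p$ of
  the matrix $\diag(\ell_u)+A$ restricted to $U$, and $G=\adj M_U$,
  padded with zeros outside $U\times U$.
\end{defn}

Let $\cO$ be the localization of $\Z[x,y]$ at the prime ideal $(p)$.
For $w\notin U$ we have $1/\ell_w\in p^{e(w)}\cO^\times$. Expanding
along the diagonal, we find that
\begin{equation}\label{eq:Phi}
  \Phi:=\frac{\det(\diag(\ell_u)+A)}{\prod_{w\notin U}\ell_w}
  =\sum_{Z\subset V\setminus U}
  \frac{\det\bigl(A[U\cup Z]+\diag(\ell_u1_{u\in U})\bigr)}
  {\prod_{w\in Z}\ell_w}
\end{equation}
lies in $\cO$. Mates have $\Phi=\Phi'$. Let $\Omega$ be a set of
vertices at distance at least $e$, and $b_w$ the column $w$ of $A$.
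Sorting the terms by $|Z\cap\Omega|$ gives
\begin{equation}\label{eq:first}
  \Phi\equiv\Phi_0-\sum_{w\in\Omega}b_w^T\cA b_w/\ell_w\pmod{p^{2e}}.
\end{equation}
Here $\Phi_0$ and $\cA$ do not involve the edges that meet $\Omega$.
The matrix $\cA$ is the adjugate on $V\setminus\Omega$, divided by
$\prod_{w\notin U\cup\Omega}\ell_w$. It is symmetric, has entries in
$\cO$, and is congruent to $G$ modulo $p$.

For odd $p$ we use level $1$ only, and $\Omega=V\setminus U$. Over
$\F_p$, put
$$W_w=(d_w-i)^{-1},\qquad\Gamma=\sum_{w\notin U}W_wb_wb_w^T,\qquad
\cL(E)=\tr(EG),$$
where $E$ is a symmetric matrix. For mates,~\eqref{eq:first} gives
\begin{equation}\label{eq:gram}
  \cL(\Gamma)-\cL'(\Gamma')=\text{constant}.
\end{equation}
The constant and the linear maps $\cL,\cL'$ depend only on $d,d'$
modulo $p^3$, on $A[U]$ and on $B[U']$.

\section{Random Matrices over Finite Fields}\label{sec:matrices}
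Fix $p$ and let $\Bbbk=\overline{\F_p}$. In this section $A$ is a
random graph on $m\to\infty$ vertices, and $C$ is a diagonal matrix of
independent uniform colours in $\F_p$. We put $A_y=A+yC$ and
$M=xI+A_y$, and write $A^{(c)}$ for the block of $A$ on the vertices of
colour $c$. By~\eqref{eq:indep}, the results apply to clusters, with
probabilities and expectations multiplied by at most $3$.

\subsection{Points of Large Corank}
\begin{lem}\label{lem:corank}
  Let $\sigma$ be an independent uniform $0/1$ vector.
  \begin{enumerate}
  \item A.a.s.\ $\sigma$ is a cyclic vector of $A_y$ over $\F_p(y)$.
  \item Let $p$ be odd. With probability $1-O(1/p)$, there is no
    $P\in\Bbbk^2$ such that $\ker M(P)$ contains a plane orthogonal to
    $\sigma$. With probability $1-O(1/p^2)$, all eigenspaces of $A$ are
    lines. The implied constants are absolute.
  \item Let $p=2$ and $\eta>0$. There is $R$ such that, with
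    probability at least $1-\eta$, $M$ has corank at most $R$ at every
    point.
  \end{enumerate}
\end{lem}
\begin{proof}
  Put $\mu=m^{0.05}$. A point $P$ of degree $e$ over $\F_p$ is
  \emph{low} if $e\le\mu$, and \emph{high} otherwise.

  \emph{Step 1.} We claim that with probability $1-e^{-cm}$, every
  subspace $T\le\F_p^m$ of dimension $t\le2\mu$ with $AT\subset T+CT$
  has two properties: its nonzero vectors have weight at least
  $m^{0.7}$, and $v+Cv'\ne0$ for $v,v'\in T$ not both zero.

  Fix $C$, using no colour more than $0.6m$ times. Given $T$, build a
  set $Y$ by repeatedly adding the support of a vector of $T$ with
  between $1$ and $m^{0.7}$ nonzero entries outside $Y$. Then
  $|Y|\le2m^{0.75}$. Write $T=T_0\oplus T_1$, where $T_0$ consists of
  the vectors supported in $Y$, with dimensions $t_0,t_1$. A random
  choice gives a set $Y_1$ of at most $m^{0.9}$ other coordinates on
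  which every nonzero vector of $T_1$ has weight at least $\sqrt m$.

  There are at most $p^{2t^2}$ candidates for $A|_T$. For
  $u\notin Y\cup Y_1$, a candidate imposes $t_0$ equations on the
  entries of row $u$ in $Y$, and $t_1$ on those in $Y_1$. They hold with
  probability at most $2^{-t_0}(p^{-t_1}+e^{-c\sqrt m})$, by Odlyzko's
  lemma and Fourier inversion. So $AT\subset T+CT$ has probability at
  most $2^{-t_0m}p^{-t_1m}e^{o(m)}$. There are at most
  $p^{t_1m}e^{o(m)}$ subspaces with given $t_0,t_1$, which disposes of
  $t_0>0$. If $v+Cv'=0$, then either $v'$ is an eigenvector of $C$, or
  $v,v'$ are independent and $v'$ determines $v$. There are at most
  $p^{(t-0.4)m}e^{o(m)}$ such $T$, and the claim follows.

  The Galois conjugates of $r$ independent vectors of $\ker M(P)$ span
  a space $T\otimes\Bbbk$ with $AT\subset T+CT$. If $\dim T\le2\mu$,
  then $A=-\Theta_1-C\Theta_2$ on $T$ for unique endomorphisms
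  $\Theta_i$ of $T$. Our vectors are joint eigenvectors of the
  $\Theta_i$, with eigenvalues the coordinates of $P$. Hence
  $\dim T\ge re$.

  \emph{Step 2.} Let $P=(x,y)$ be low, $q=p^e$, $r\in\{1,2\}$ and
  $t=re$. By Step 1, $r$ independent kernel vectors over $\F_q$ form an
  element $v\in(\F_q^r)^m$ that is \emph{spread}: each nonzero
  $\F_p$-linear form on $\F_q^r$ is nonzero on at least $m^{0.7}$ of
  the $v_u$. For spread $v$ and any $b$, we claim that
  \begin{equation}\label{eq:Av}
    \Prob(Av=b)\le2p^{-tm+t(t-1)/2}\qquad(p\text{ odd}).
  \end{equation}
  For $p=2$ the bound is $2^{-tm+t(t+1)/2}$, by linear algebra.

  To prove~\eqref{eq:Av}, use Fourier inversion over $m$-tuples
  $(w_u)$ of linear forms. Each pair with $w_u(v_{u'})+w_{u'}(v_u)\ne0$
  contributes a factor at most $\cos(\pi/p)$. Call $u$ exceptional if
  it lies in more than $m^{0.6}$ such pairs, and let $j$ be the number
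  of exceptional indices. The terms with $j\ge m^{0.7}/2$ sum to
  $o(1)$. Otherwise choose a basis $v_{u_1},\dots,v_{u_t}$ with
  unexceptional indices, and define a bilinear form by
  $\omega(\cdot,v_{u_i})=-w_{u_i}$. For all but $O(tm^{0.6})$ indices
  $u'$ we have $w_{u'}=\omega(v_{u'},\cdot)$. As $v$ is spread, it
  follows that $w_u=-\omega(\cdot,v_u)$ for all unexceptional $u$, and
  then that $\omega$ is skew. So these terms sum to at most
  $p^{t(t-1)/2}\sum_j(mp^te^{-cm^{0.6}})^j$, proving~\eqref{eq:Av}.

  If $M(P)v=0$, then $\sum_u\omega(v_u,(x+yC_{uu})v_u)=0$ for every
  alternating $\F_p$-form $\omega$. Apply Fourier inversion to this
  condition, with $v$ and $C$ uniform. If $\omega(v,xv)$ or
  $\omega(v,yv)$ is a nonzero quadratic form, the term of $\omega$ is
  at most $e^{-cm}$. Otherwise $x$ and $y$ are self-adjoint for
  $\omega$, so $\omega$ is the trace of an $\F_q$-bilinear form. There
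  are $q^{r(r-1)/2}$ such $\omega$ for odd $p$, and at most $q$ for
  $p=2$, $r=1$.

  Thus the expected number of spread solutions is $O(q)$ for odd $p$
  and $r=2$, and $O(q^2)$ for $p=2$ and $r=1$. On the event of Step 1,
  corank at least $2$ therefore has probability $O(q^{-3})$ for odd
  $p$. For $p=2$, corank at least $R$ has probability $O(q^{2-R})$.
  There are at most $q^2$ points of degree $e$, and at most $q$ on the
  line $y=0$. This proves (2) and (3) at low points.

  \emph{Step 3.} We may assume Step 1 for all graphs obtained by
  deleting at most two vertices. By Odlyzko's lemma, a kernel vector at
  a high point is then orthogonal to an independent $0/1$ vector with
  probability at most $2^{-\mu}$. If $u$ is in the support of
  $\ker M(P)$, deleting $u$ lowers the corank by one, and the
  neighbourhood of $u$ is orthogonal to the new kernel.

  Fix $y_0$ of degree more than $\mu$. A line $y=\text{constant}$
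  contains at most $m$ zeros of the determinant. So by a union bound,
  a.a.s.\ no high point of $y=0$ or $y=y_0$ has corank at least $2$,
  either in the graph or after deleting one vertex. Every component of
  $\det M=0$ meets $y=y_0$. Hence each of these graphs has finitely
  many points of corank at least $2$, at most $m^2$ by B\'ezout's
  theorem. By a second union bound, a.a.s.\ no high point has corank at
  least $3$, and $\sigma$ is not orthogonal to the kernel at any high
  point of corank $2$, nor at any zero of $\det M$ on $y=y_0$. The last
  assertion makes $\sigma$ cyclic for $A_{y_0}$.
\end{proof}

\subsection{Odd Primes}
\begin{prop}\label{prop:kernel}
  For odd $p$, the kernel of $E\mapsto\tr(E\adj M)$ on symmetric
  matrices has expected dimension $O(m^2/p)$.
\end{prop}
\begin{proof}
  Let $u$ be the last vertex, with colour $c$ and neighbourhood
  $\sigma$. Outside an event of probability $O(1/p)$, the conclusions
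  of Lemma~\ref{lem:corank} hold for $\sigma$ and the other vertices,
  and all eigenspaces of $A$ and of its blocks are lines. Then the
  basis vector $e_u$ is cyclic for $A_y$.

  If $E$ is in the kernel, it is orthogonal to all powers of $A_y$. So
  $E=[A_y,Z]$ for a unique skew matrix $Z$ over $\Bbbk(y)$. Suppose $Z$
  is a polynomial of positive degree. Its leading coefficient commutes
  with $C$, and its diagonal blocks commute with the $A^{(c')}$. But a
  symmetric matrix whose eigenspaces are lines commutes only with
  symmetric matrices. So a polynomial $Z$ is constant and commutes with
  $C$; such $Z$ span $O(m^2/p)$ dimensions.

  It remains to bound the polar parts of $Z$. They lie in the module
  $\mathcal T_c$ of skew matrices over $\Bbbk(y)/\Bbbk[y]$ that commute
  with $A_y$, on which $x$ acts as $-A_y$. The map $Z\mapsto Ze_u$ sends
  $\mathcal T_c$ into
  $$\mathcal N=\{z\in(\Bbbk(y)/\Bbbk[y])^m:\ e_u^TA_y^jz=0\text{ for
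    all }j\ge0\}.$$
  This module does not depend on $c$. Its dimension is the degree of
  $\det(e_u,A_ye_u,\dots)$, at most $m^2$. A nonzero element of
  $\mathcal T_c$ killed by the maximal ideal of $P$ gives a skew matrix
  $Z_0\ne0$ with $M(P)Z_0=0$. Its rank is at least $2$, so $P$ is not
  on $y=0$, and $Z_0e_u\ne0$ by Lemma~\ref{lem:corank}(2). Hence the
  map is injective, and at each point of the support of $\mathcal T_c$
  there is a kernel vector $v$ with $v_u=1$.

  If $v,v'$ are such vectors for two colours $c,c'$ at the same point,
  pairing them gives $y(c-c')=0$. So the supports for different colours
  are disjoint, and $\sum_c\dim\mathcal T_c\le m^2$. Now average over
  $c$.
\end{proof}

Call a cluster modulo $p$ \emph{good} if the kernel of $\cL$, on
matrices supported in $U\times U$, has dimension at most
$p^{-1/2}|U|^2$. With probability $1-O(p^{-1/4})$, all but $p^{3/4}$ of
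the $p$ clusters are good.

\subsection{The Prime Two}
Now $p=2$. Call $(A,C)$ \emph{rich}, with parameter $c_0$, if the
entries $(\adj M)_{uv}$ with $u,v$ of different colours span a space of
dimension at least $c_0m^2$.

\begin{prop}\label{prop:rich}
  For every $\eta>0$ there is $c_0>0$ such that $(A,C)$ is rich with
  probability at least $1-\eta$.
\end{prop}
\begin{proof}
  Remove the last vertex, and keep the notation $A,M$ for the rest. Put
  $\cR=M^{-1}$. Outside an event of probability $\eta/2$, the colour
  classes are balanced, all but $o(2^m)$ vectors are cyclic, and $M$
  and both $xI+A^{(c)}$ have corank at most $R$ everywhere. Suppose
  that a proportion $\eta/2$ of the neighbourhoods $\sigma$ of the last
  vertex give a graph that is not rich. We bound $c_0$ from below;
  constants depend on $\eta$ only.

  On the old vertices, the adjugate of the whole matrix is $\det M$
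  times
  $$(\ell-\sigma^T\cR\sigma)\cR+\cR\sigma\sigma^T\cR,$$
  where $\ell$ is the last diagonal entry. Let $E$ range over symmetric
  matrices whose two diagonal blocks vanish. If the four vectors
  $\sigma,\sigma+a,\sigma+b,\sigma+a+b$ are all of the above kind,
  adding their adjugates shows that
  \begin{equation}\label{eq:ab}
    E\mapsto a^T\cR E\cR b
  \end{equation}
  has rank at most $4c_0m^2$. By Cauchy--Schwarz there is a cyclic $a$
  for which this holds for a positive proportion of the $b$. These $b$
  span a space $\mathcal V$ of codimension $j=O(1)$, each element of
  which is a sum of $O(1)$ of them. So~\eqref{eq:ab} has rank
  $O(c_0m^2)$ for all $b\in\mathcal V$. The same holds for
  $b\in\mathcal V\otimes\Bbbk$: a nonzero polynomial of degree $r$ has
  average multiplicity at most $r/2$ at the $\F_2$-points~\cite{dkss},
  and we apply this to a largest nonzero minor.

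  Put $s=1/y$, $\hat A=C+sA$ and $\check A=(\hat A^2-\hat A)/s$. At
  $s=0$ the matrix $\check A$ is $A^{(0)}\oplus A^{(1)}$. Consider the
  $\Bbbk[y,A_y]$-module of polynomial vectors, and the
  $\Bbbk[[s]][\hat A,\check A]$-module of power series vectors. Each
  needs at most $R$ generators at each maximal ideal. Since
  $\mathcal V$ contains a cyclic vector, a basis of $\mathcal V$ can be
  completed to a basis over $\Bbbk(y)$ by $j$ vectors $A_y^iv$ with
  $v\in\mathcal V$ and $i\le j$. So in both modules the submodule
  generated by $\mathcal V$ has colength at most $j^2$, and needs at
  most $R+3j^2$ generators locally. The supports have dimension one.
  Hence $R+3j^2+1$ generic vectors $b_i\in\mathcal V\otimes\Bbbk$
  generate both submodules.

  It now suffices to show that the common kernel of the
  maps~\eqref{eq:ab} for the $b_i$ has dimension $O(m)$. Let $E$ be in
  it. As $a$ is cyclic, there is a unique $Z$ over $\Bbbk(y)$ with
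  $$a^TA_y^hZ=\sum_{l<h}a^TA_y^lEA_y^{h-1-l}$$
  for all $h$ less than the number of vertices. Then $a^TZ=0$ and
  $Zb_i=0$, and $[A_y,Z]-E$ has rank at most one. Since
  $\cR[A_y,Z]\cR=Z\cR-\cR Z$, this difference is killed by each
  map~\eqref{eq:ab}. By cyclicity it is zero.

  So the commutators of $Z$ with $A_y$, $\hat A$ and $\check A$ are
  regular in the respective modules. Therefore $Z$ maps both submodules
  to regular vectors, and $Z$ agrees on $\mathcal V$ with a constant
  matrix $Z_0$. On the vectors $v\in\mathcal V$ with
  $Av,Cv\in\mathcal V$ we get $[C,Z_0]v=0$ and $Ev=[A,Z_0]v$. If these
  equations held for all $v$, then $Z_0$ would be block diagonal and
  commute with both $A^{(c)}$, leaving at most $Rm$ dimensions. They
  hold in codimension $3j$, leaving at most $Rm+6jm$.
\end{proof}

For $T\le\F_2^m$, let $[T]$ be the span of the entries of the vectors
$(\adj M)t$ with $t\in T$. Let $\|T\|$ be the larger dimension of the
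projections of $T$ to the two colour classes, each taken modulo its
all-ones vector. Thus $\|T\|\ge\frac12\dim T-1$.

\begin{lem}\label{lem:expand}
  Fix $C$ and $T$, with $r=\|T\|\ge1$. The probability that $(A,C)$ is
  rich and $\dim[T]\le crm$ is at most $2^{-crm}$, for some
  $c=c(c_0)>0$.
\end{lem}
\begin{proof}
  We may assume $r\le c_0m/100$. Choose $t_1,\dots,t_r\in T$ whose
  parts in, say, colour $0$ are independent modulo $\one$. Let $m_0$ be
  the size of that class. Its orthogonal group preserves the law of $A$
  and richness. So we may fix a rich $A$ and apply a uniform orthogonal
  $g$ to $T$. Given $gt_1,\dots,gt_{i-1}$, the colour $0$ part of $gt_i$
  is uniform on a set of size at least $2^{m_0-i-1}$. Indeed the maps
  $v\mapsto v+(v\cdot z)z$, with $z$ orthogonal to
  $\one,t_1,\dots,t_{i-1}$ and $z\cdot t_i=1$, fix the earlier vectors
  and add $z$ to $t_i$.

  Applying linear functionals entrywise to $\adj M$ gives a space of
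  matrices. Let $K_i$ be its subspace killing $gt_1,\dots,gt_{i-1}$, so
  that $\dim[gT]=\sum_i\dim K_igt_i$. The off-diagonal blocks of $K_i$
  span at least $c_0m^2/2$ dimensions. So all but a proportion
  $2^{-cm^2}$ of them have rank at least $c_0m/8$. If $t$ has a uniform
  colour $0$ part, it follows that
  $\Ex\,2^{-\dim K_it}\le2^{1-c_0m/8}$. Hence, given the past,
  $\dim K_igt_i\le c_0m/16$ has probability at most
  $2^{i+2-c_0m/16}\le2^{-c_0m/32}$. The probability that this happens
  for half of the $i$ is at most $2^{-crm}$.
\end{proof}

\section{Approximate Reconstruction}\label{sec:approx}
In this section $\cS$ is a set of graphs of probability at least
$\delta>0$, and $\beta$ is an injection assigning to each $A\in\cS$ a
mate $B=\beta(A)$.

\begin{prop}\label{prop:approx}
  For every $\gamma>0$ and large $n$, there are a permutation $\pi$ and
  a graph $\Delta$ such that $\beta(A)$, relabelled by $\pi$, equals
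  $A\oplus\Delta$ for a set of $A\in\cS$ of probability at least
  $2^{-\gamma n^2}$.
\end{prop}

Call a set of graphs \emph{dense} if it has probability $2^{-o(n^2)}$.
Let $P\le\log n$ tend to infinity so slowly that the preceding results
hold for all primes up to $P^2$ at once. Put
$\varphi=(\log P)^{-1/2}$, and let $\mathcal P$ be the set of primes in
$[P,P^{1+\varphi}]$. Then $\sum_{p\in\mathcal P}1/p\sim\varphi$.

For all clusters of all $p\in\mathcal P$, fix the data on
which~\eqref{eq:gram} depends, and the component of $\Gamma[U]$ in the
kernel of $\cL$. The former take $o(n^2)$ bits because $\varphi\to0$.
By Proposition~\ref{prop:kernel} and Markov's inequality so do the
latter, for at least half of $\cS$. We obtain a dense set
$\cS_0\subset\cS$ on which the clusters are fixed and
\begin{equation}\label{eq:affine}
  \Gamma[U]\text{ is a fixed affine function of }\Gamma'[U'],
  \text{ for every cluster }U.
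\end{equation}

\subsection{Squares}
Fix a dense $\cS_1\subset\cS_0$ and a set $R\subset V$ with
$|R|\le n/10$. Put $N=n^2/2$, $N_1=|R|^2/2$ and $N_2=(n-|R|)^2/2$.
Split $B$ as $(B_0,B_1,B_2)$, where $B_1=B[R]$, $B_2=B[V\setminus R]$,
and $B_0$ is the rest. A \emph{square} is a quadruple
$B^{ij}=(B_0,B_1^i,B_2^j)$, $i,j\in\{1,2\}$, of elements of
$\beta(\cS_1)$. By Cauchy--Schwarz there are $2^{N+N_1+N_2-o(n^2)}$
squares; any set of squares of such a size is called dense.

Let $A^{ij}=\beta^{-1}(B^{ij})$, and let $z_u\in\{0,1\}^{4n}$ consist
of the rows $u$ of these four matrices. A product $B_{uw}B_{vw}$ never
involves both $B_1$ and $B_2$. So~\eqref{eq:affine} gives
\begin{equation}\label{eq:orth}
  \langle z_u,z_v\rangle:=\sum_{w\notin U}W_w\sum_{i,j}(-1)^{i+j}
  A^{ij}_{uw}A^{ij}_{vw}=0\text{ in }\F_p,\qquad u,v\in U.
\end{equation}
We read $2n$ \emph{letters} in $z_u$: first the pairs
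$(A^{11}_{uw},A^{21}_{uw})$ for $w=1,\dots,n$, then the entries
$A^{12}_{uw}$. The \emph{directions} are $(1,0)$, $(0,1)$, $(1,\pm1)$
for the first $n$ letters, and $1$ for the others.

\begin{lem}\label{lem:letters}
  There are spaces $D_1,\dots,D_{2n}$ spanned by directions, with
  $\sum\dim D_i\le2n+o(n)$, and a dense set of squares on which the
  $i$th letter of $z_u$ is determined modulo $D_i$ by $u$ and the
  earlier letters of $z_u$.
\end{lem}
\begin{proof}
  Fix small $\gamma,\eta>0$, to be sent to $0$ slowly at the end, and a
  large $k=k(\gamma,\eta)$. Take a uniform square.

  \emph{Conditioning.} Let $R_0$ contain each vertex independently with
  probability $\tau$, and let $f$ consist of $R_0$ and the rows it
  indexes. Let $I(u,v)$ be the mean information between $z_u$ and $z_v$
  given the rows in $R_0\setminus\{u,v\}$. The mean entropy of $z_u$
  given the rows in $R_0\setminus\{u\}$ is at most $4n$, and has
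  derivative $-\sum_vI(u,v)$ in $\tau$. So we may choose
  $\tau\in[\sqrt\varphi/2,\sqrt\varphi]$ for which $I(u,v)$ has average
  $O(\varphi^{-1/2})$.

  Choose $p\in\mathcal P$ with probability proportional to $1/p$, a
  uniform cluster $U$, and independent uniform $u_1,\dots,u_{2k}\in U$.
  With probability $1-o(1)$ the $u_i$ are distinct, and no two share a
  cluster for another prime of $\mathcal P$. A given pair sharing just
  one cluster is $(u_i,u_j)$ with probability $O(1/\varphi n^2)$.
  Adding a uniform vertex of $U$ to $R_0$ multiplies the probability of
  an outcome $R'$ by $|R'\cap U|/\tau|U|$, which is at most $2$ for all
  but exponentially rare outcomes. So on the event just described, each
  $I(z_{u_i};z_{u_j}\mid f,z_{u_1},\dots,z_{u_{i-1}})$ with $i<j$ has
  mean $O(\varphi^{-3/2})$. By the chain rule, with probability
  $1-o(1)$,
  \begin{equation}\label{eq:KL}
    \parbox{0.85\linewidth}{given $f$ and the $u_i$, the relative
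      entropy of the joint law of the $z_{u_i}$ with respect to the
      product of its marginals is $o(\log P)$.}
  \end{equation}

  \emph{The spaces $D_i$.} A value of the $i$th letter of $z_u$ is
  \emph{likely} if it has probability at least $\eta$ given $f$ and the
  earlier letters of $z_u$. A direction is \emph{active} at $(u,i)$ if
  it is the difference of two likely values. Let $D_i$ be spanned by
  the directions active at $(u,i)$ for at least $\eta n$ vertices $u$.
  With probability at least $3/4$, for all but $O(\eta n^2)$ pairs
  $(u,i)$ the letter is likely and all active directions lie in $D_i$;
  the letter is then determined modulo $D_i$. If
  $\sum\dim D_i\le(2+2\gamma)n$ with probability at least $1/2$, we
  finish by fixing $f$, the $D_i$, and the exceptional letters. Assume
  the contrary.

  Call a $k$-tuple of rows \emph{full} if, summing over $i$ the
  dimension of the span of the directions active at $i$ in at least one
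  of its rows, we get at least $(2+\gamma)n$. The partitions into
  clusters are nearly independent for different primes. So by Bessel's
  inequality, the density in our random $U$ of any given set of
  vertices differs from its density in $V$ by $o(1)$ in mean square.
  Hence for large $k$ the two tuples $u_1,\dots,u_k$ and
  $u_{k+1},\dots,u_{2k}$ are both full with probability at least $1/3$.
  Their sums are always orthogonal, by~\eqref{eq:orth}.

  An event of probability at least $1/10$ under a law $\nu$ has
  probability at least $2^{-10(K+1)}$ under a law from which $\nu$ has
  relative entropy $K$. So by~\eqref{eq:KL} there are $f$ and $U$ with
  the following property. If the $2k$ pairs $(u_i,z_{u_i})$ are sampled
  \emph{independently} given $f$, then with probability at least
  $p^{-o(1)}\ge2/p$ both tuples are full and their sums are orthogonal.

  \emph{Contradiction.} Let $\nu$ be the law on $\F_p^{4n}$ of the sum
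  of one such tuple, restricted to the event that it is full. For some
  nontrivial additive character $\mathbf e$,
  $$\Bigl|\sum_{z,z'}\nu(z)\nu(z')\mathbf e(\langle z,z'\rangle)\Bigr|
  \ge1/p.$$
  Let $\nu_l$ be the convolution of $l$ copies of $\nu$ and $l$ copies
  of its reflection. By H\"older's inequality, used twice, the same sum
  for $\nu_l$ is at least $p^{-4l^2}$. The form has rank $4(n-|U|)$, so
  by Lindsey's inequality that sum is at most
  $p^{2n+2|U|}\max\nu_l$.

  To bound $\max\nu_l\le\max\nu^{*l}$, sample $l$ tuples and reveal
  their letters in order. At step $i$, let $\delta_i$ be the dimension
  of the span of the directions active in at least $l_0$ of the tuples;
  it is determined by the past. For $l_0$ a large multiple of $p^3$,
  Fourier inversion shows that the sum of the $i$th letters takes no
  value with conditional probability more than
  $(1+\gamma/100)p^{-\delta_i}$. If all tuples are full and $l/l_0$ is
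  a large constant, then $\sum\delta_i\ge(2+\gamma/2)n$. Multiplying
  the conditional bounds gives $\max\nu^{*l}\le p^{-(2+\gamma/3)n}$.
  Since $|U|=o(n)$ and $p\le\log^2n$, this is a contradiction.
\end{proof}

\begin{lem}\label{lem:block}
  There are a set $R^*$ with $|R^*|\le|R|+o(n)$ and a dense subset of
  $\cS_1$ on which the entries of $B$ outside $R\times R$ determine the
  entries of $A$ outside $R^*\times R^*$.
\end{lem}
\begin{proof}
  Take a uniform square from the set of Lemma~\ref{lem:letters}. Then
  $$H(A^{11},A^{21})=N+N_1-o(n^2),\qquad
  H(A^{12}\mid A^{11},A^{21})=N_2-o(n^2).$$
  Reveal the pairs $u<w$ in increasing order of $w$, then of $u$. Each
  entry is constrained by both of its rows. Thus $A^{12}_{uw}$ is
  determined unless $D_{n+u}$ and $D_{n+w}$ are both nonzero, so at
  least $n-|R|-o(n)$ of the $D_{n+w}$ are nonzero. If $n_j$ counts the
  $w\le n$ with $\dim D_w\ge j$, we get $n_1+n_2\le n+|R|+o(n)$.

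  Likewise $(A^{11}_{uw},A^{21}_{uw})$ is determined modulo
  $D_u\cap D_w$, so
  $$N+N_1-o(n^2)\le\sum_{u<w}\dim(D_u\cap D_w)\le(n_1^2+n_2^2)/2.$$
  By convexity $n_1=n-o(n)$ and $n_2=|R|+o(n)$, and all but $o(n)$ of
  the lines among the $D_w$ equal one line $D$. Put
  $R^*=\{w:D_w\ne D\}$.

  Suppose $D$ is spanned by $(1,\pm1)$. Only one of its cosets contains
  two points of $\{0,1\}^2$. Since the bound on the entropy is attained
  up to $o(n^2)$, on average all but $o(n^2)$ of the letters outside
  $R^*\times R^*$ lie in that coset. So the entries of $A^{11}$ outside
  $R^*\times R^*$ have entropy $o(n^2)$ given $A^{21}$. Also
  $I(A^{11};A^{21}\mid B_0,B_2^1)=o(n^2)$. Hence these entries have
  entropy $o(n^2)$ given $(B_0,B_2^1)$. As $H(A^{11})=N-o(n^2)$, they
  lie, for a dense set of $A^{11}$, in a list of size $2^{o(n^2)}$
  determined by $(B_0,B_2^1)$. Fixing their position in the list proves
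  the lemma.

  It remains to exclude $D=\langle(0,1)\rangle$, the case $(1,0)$ being
  symmetric. The pair $(A^{11},A^{21})$ is then determined by $A^{21}$
  and $A^{11}[R^*]$, so these bits have entropy within $o(n^2)$ of
  their number. Condition on those in the rows $R^*$, and put
  $X=A^{21}[V\setminus R^*]$, of size $m$. For $u,w\notin R^*$, the
  entry $A^{11}_{uw}$ is a function of the entries of row $u$ of $X$
  that precede $w$. The same holds with $u$ and $w$ exchanged.

  Let $h_j$ be the mean entropy of a row of $X$ given $j$ other random
  rows. The $h_j$ decrease, $h_j\le m-j$, and
  $\sum h_j\ge m^2/2-o(n^2)$. So $h_j=m-j-o(n)$ for all $j$, and
  $h_j-h_{j+1}\le1+o(1)$ for some $j\le n/10$. Condition on $j$ random
  rows. Two further rows $u,w$ share on average $1+o(1)$ bits of
  information, and each determines both $X_{uw}$ and $A^{11}_{uw}$. But
  $X_{uw}$ has on average entropy $1-o(1)$ given the earlier entries of
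  row $u$, hence given $A^{11}_{uw}$. So $A^{11}_{uw}$ has average
  entropy $o(1)$. We conditioned on fewer than $n^2/4$ bits, which
  contradicts $H(A^{11})=N-o(n^2)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:approx}}
For each $R$, repeated use of Lemma~\ref{lem:block} cuts all but a
proportion $o(1)$ of $\cS_0$ into $2^{o(n^2)}$ pieces on which its
conclusion holds. (The lemma applies to arbitrary sequences, so its
error terms are uniform in $R$ and in subsets of relative size at least
$1/n$.) Let $R^*(A)$ be the set attached to the piece containing $A$.

Let $A$ be uniform in a dense set. Say that sets $T,T^*$ of pairs
\emph{correspond} if
$H(B_T\mid A_{T^*})+H(A_{T^*}\mid B_T)=o(n^2)$. This quantity is
$2H(B_T,A_{T^*})-|T|-|T^*|+o(n^2)$. So corresponding sets have the same
size up to $o(n^2)$, and by submodularity the relation is preserved by
unions and intersections. On a piece, the complements of $R\times R$
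and $R^*\times R^*$ correspond; hence $|R^*|=|R|+o(n)$. If $R_1,R_2$
are disjoint, take unions on each dense cell of the common refinement
of their pieces. We get $|R_1^*\cap R_2^*|=o(n)$ for all but a
proportion $o(1)$ of the $A$.

Fix $k\ge20$ and a uniformly random partition $R_1,\dots,R_k$ of $V$.
For most $A$ and all but $o(n)$ vertices $u$, the function
$f(R)=1[u\in R^*(A)]$ therefore satisfies $\sum_if(R_i)=1$ with
probability $1-o(1)$. In the Fourier expansion for the product measure
of parameter $1/k$, the variance of this sum is
$$k\sum_{T\ne\emptyset}\hat f(T)^2
\Bigl(1+(k-1)\bigl(\tfrac{-1}{k-1}\bigr)^{|T|}\Bigr).$$
So $f$ has mean $1/k+o(1)$ and weight $o(1)$ above degree one. The
Friedgut--Kalai--Naor theorem, in its biased form~\cite{fkn,jow},
states that for a fixed bias a Boolean function with weight $o(1)$
above degree one is $o(1)$-close to a function of one coordinate. By
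its mean, $f$ is close to $1[\pi(u)\in R]$ for some vertex $\pi(u)$.

Restrict to a dense set on which the map $\pi:V\to V$ is fixed. For
most $R$ of density $1/k$, the complements of $R\times R$ and
$\pi^{-1}R\times\pi^{-1}R$ now correspond. In particular
$|\pi^{-1}R|=|R|+o(n)$, so the fibres of $\pi$ have size $o(n)$. Take a
random partition into $2k$ parts, and intersect over the sets
$R=R_i\cup R_j$ with $\{i,j\}\ne\{1,2\}$. We find that $R_1\times R_2$
and $\pi^{-1}R_1\times\pi^{-1}R_2$ correspond.

Let $\Sigma(R_0)$ consist of the rows $R_0$ of $B$ and the rows
$\pi^{-1}R_0$ of $A$. Apply the chain rule to the blocks
$A[\pi^{-1}a,\pi^{-1}b]$ with $(a,b)\in R_1\times R_2$. All entries of
$B$ and blocks of $A$ indexed by other pairs are part of
$\Sigma((R_1\cup R_2)\setminus\{a,b\})$. Averaging over the partition,
we obtain a set $R_0$ such that $\Sigma=\Sigma(R_0)$ has $O(n^2/k)$
bits and
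$$\sum_{a\ne b}H\bigl(A[\pi^{-1}a,\pi^{-1}b]\mid B_{ab},\Sigma\bigr)
=o(n^2).$$
Since $H(A)=N-o(n^2)$, the image of $\pi$ misses only $O(n/k)$
vertices. Change $\pi$ on $O(n/k)$ vertices to make it a permutation,
and relabel $B$.

Each $A_{uw}$ can now be predicted from $B_{uw}$ and $\Sigma$, with
$O(n^2/k)$ errors on average. Given $\Sigma$, each prediction is
$B_{uw}$, $1-B_{uw}$ or a constant. Again because $H(A)=N-o(n^2)$, on
average only $o_k(1)n^2$ are constants, where $o_k(1)\to0$ as
$k\to\infty$. So with probability at least $1/2$, the graph $A\oplus B$
lies in a fixed list of size $2^{o_k(1)n^2}$. Take $k$ large and the
most frequent member of the list.\qed

\subsection{Switching}
Let $B=A\oplus\Delta$, let $p$ be an odd prime and $U$ a cluster. For
$w\notin U\cup U'$ put $\tau_w=\diag((-1)^{\Delta_{uw}})$, and let
$\rho_w$ be the rank of
$$E\mapsto W_w\cL(E)-W'_w\cL'(\tau_wE\tau_w).$$

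\begin{lem}\label{lem:rho}
  Fix $p$ and $\gamma>0$. For every $\Delta$, the probability that $B$
  is a mate of $A$ and that, for some cluster, more than $\gamma n$
  vertices have $\rho_w>\gamma n^2$, is at most $2^{-cn^2}$.
\end{lem}
\begin{proof}
  Fix the residues of $d,d'$ modulo $p^3$, at a cost $2^{O(n)}$, and
  fix $A[U\cup U']$. This determines the set $\Omega$ of the vertices in
  question. Leave free only the entries in
  $(U\cup U')\times\Omega$. Then~\eqref{eq:gram} prescribes a sum of
  independent quadratic functions, one of each column $w\in\Omega$. The
  coefficients of the products of distinct variables span at least
  $\rho_w-n$ dimensions. Split the variables in two so that the cross
  coefficients span at least half as many.

  Apply a uniform linear functional to the values. At most $p^{2rn}$
  matrices have rank at most $r$. So outside an event of probability
  $2^{-cn^2}$, the cross block has rank $r\ge cn$ for every $w$. Such a
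  quadratic function has bias at most $e^{-cr}$. Indeed, by
  Cauchy--Schwarz the squared bias is at most the mean of
  $\cos(\pi/p)^j$, where $j$ is the weight of the image under the cross
  block of a difference of two random $0/1$ vectors. By Odlyzko's lemma
  $j\ge r/10$ outside an event of probability
  $2^{\psi(0.1)r-0.9r}$. Fourier inversion completes the proof.
\end{proof}

\begin{defn}[Reduced Pairs]
  Given $A$ and $B$, relabel $B$ and choose $\iota\in\{0,1\}$ and a
  diagonal matrix $\epsilon$ of signs so that
  $\tilde S=(-1)^\iota\epsilon S'\epsilon$ differs from $S$ in as few
  places as possible. The pair is then \emph{reduced}. The places where
  they differ form a graph $\Delta^\circ$, and the \emph{weight} of a
  vertex is its degree in $\Delta^\circ$.
\end{defn}

\begin{cor}\label{cor:close}
  For all $A\in\cS$ outside a set of probability $o(1)$, the reduced
  pair of $A$ and $\beta(A)$ has $|\Delta^\circ|=o(n^2)$.
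\end{cor}
\begin{proof}
  Suppose that $|\Delta^\circ|>\theta n^2$ on a subset of probability
  at least $\theta$. Take two large primes $p<p'$, and discard the
  graphs with too many clusters that are not good.
  Proposition~\ref{prop:approx} and Lemma~\ref{lem:rho} give a graph
  $A$ in the subset and a labelling of its mate such that, for every
  cluster of either prime, all but $\gamma n$ vertices $w\notin U\cup U'$
  have $\rho_w\le\gamma n^2$. Here $\gamma$ is as small as we wish.

  Let $U$ be good, let $w,w'$ be two such vertices, and put
  $g=\tau_w\tau_{w'}$. For a scalar $\lambda$, we have
  $\cL(gEg-\lambda E)=0$ for all $E$ in a subspace of codimension at
  most $2\gamma n^2$. So $g_ug_v=\lambda$ for all but
  $O(p^{-1/2})|U|^2$ pairs in $U$, and $g$ is constant on all but
  $O(p^{-1/2})|U|$ vertices of $U$. Thus
  $$\Delta_{uw}+\Delta_{uw'}+\Delta_{vw}+\Delta_{vw'}\equiv0\pmod2$$
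  with probability $1-O(p^{-1/4})$, for random $w,w'$ and random $u,v$
  in a common cluster of $p$, or of $p'$. Passing through a vertex
  congruent to $u$ modulo $p$ and to $v$ modulo $p'$, we get the same
  for independent $u,v$. Fixing $v,w'$ gives
  $\Delta_{uw}\equiv\xi_u+\xi'_w$ on most pairs. By symmetry
  $\xi+\xi'$ is nearly constant. So $|\Delta^\circ|=O(p^{-1/4})n^2$, a
  contradiction.
\end{proof}

\section{Estimates at the Prime Two}\label{sec:two}
Here $p=2$, $B=A\oplus\Delta$ for a fixed $\Delta$, and $r$ is the rank
of $\Delta$ over $\F_2$. At level $k$, the value of $\Phi$ modulo
$2^{k+2}$ depends only on the degrees modulo $2^{2k+2}$. We replace
$d,d'$ by fixed vectors of residues $a,a'$, one a permutation of the
other, with balanced classes, and keep $A$ uniform. For a cluster $U$,
let $\rho$ be the dimension of the span of the entries of $G-G'$ in
$U\times U$.

\begin{lem}\label{lem:quad}
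  Let $U$ be rich. Let $\Omega$ be a set of at least $c_1n$ vertices on
  which the distances $e,e'$ are constant, with $2\le e\le e'$. Given
  all entries outside $U\times\Omega$, the congruence
  $\Phi\equiv\Phi'\bmod2^{e+2}$ has probability at most $2^{1-c\rho}$.
\end{lem}
At level $k\ge9$ such a set always exists, since about half of the
vertices have $e'=k$ and few have $e\le1$.
\begin{proof}
  Divide~\eqref{eq:first} by $2^e$. The congruence prescribes, in
  $\cO/4\cO$, a sum of independent terms
  $\xi^T\Xi_w\xi+2\xi\cdot\zeta_w$, where $\xi\in\{0,1\}^U$ is the free
  part of column $w$. The matrix $\Xi_w$ is symmetric. Modulo $2$ it is
  $(G-G')/y$ if $e=e'$, and $G/y$ otherwise; in both cases its entries
  span $\rho_1\ge c\rho$ dimensions.

  Apply a uniform homomorphism to $\Z/4$. As $\cO/4\cO$ is free over
  $\Z/4$, the image of $\Xi_w$ modulo $2$ is uniform in a space of
  dimension $\rho_1$, and is the same for all $w$. Its rank is at least
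  $j=\lceil\rho_1/4n\rceil$ with probability at least
  $1-2^{-\rho_1/2}$. The Gauss sum of each term then has modulus at
  most $2^{-j/2}$. So the probability is at most
  $2^{-\rho_1/2}+2^{-j|\Omega|/2}$.
\end{proof}

\begin{prop}\label{prop:rank}
  Fix $k\ge10$ and $\eta>0$. There are constants $c,C$ and an event of
  probability at least $1-\eta$ with the following property. For every
  $\Delta$ and $s$, the probability that this event holds, that $B$ is
  a mate of $A$, and that exactly $s$ vertices have
  $d'_u\not\equiv d_u\bmod2^k$, is at most $2^{Cn-c(r+s)n}$.
\end{prop}
\begin{proof}
  The event is that the residue classes are balanced and all clusters
  of levels $k-1$ and $k$ are rich; see Proposition~\ref{prop:rich}.
  Summing over $a,a'$ costs $2^{Cn}$, and we may assume that $r+s$ is
  large. In each case below we name a cluster and a space $T$ of
  dimension at least $c(r+s)$. By Lemma~\ref{lem:expand} we may then
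  assume $\dim[T]\ge c(r+s)n$. We use small constants
  $\delta_1\ll\delta_2$.

  \emph{Case 1: $s\ge\delta_1r$.} Some cluster of level $k$ has
  $|U\setminus U'|\ge2^{-k}s$. Take $T=\F_2^{U\setminus U'}$. The
  corresponding rows of $G'$ vanish, so $\rho\ge\dim[T]$, and
  Lemma~\ref{lem:quad} applies.

  \emph{Case 2: $s<\delta_1r$, and $\Delta[U]$ has rank at least
    $2^{-k}r$ for a cluster $U$ of level $k-1$.} Let $T$ be spanned by
  the rows $u$ of $\Delta[U]$ with $a_u\equiv a'_u\bmod2^k$. For mates
  $\det M_U=\det M'_{U'}$, so the rows $u$ of $M_UG$ and $M'_{U'}G'$
  agree. Hence row $u$ of $\Delta G$ is a combination of rows of
  $G-G'$, with coefficients in the span of $1,x,y$, and of rows of
  $G,G'$ indexed by $U\triangle U'$, with constant coefficients. So
  $\dim[T]\le3\rho+2sn$, and Lemma~\ref{lem:quad} applies.

  \emph{Case 3: neither.} There are clusters $U,U_1$ of level $k$, with
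  $U_1$ at distance $e\ge2$ from $U$, such that $\Delta$ has rank at
  least $4^{-k}r/2$ on $U\times U_1$. Choose $\Omega\subset U_1$ on
  which $a\equiv a'\bmod2^k$, indexing at least $4^{-k}r/4$ independent
  columns $\delta_w\in\F_2^U$ of $\Delta$. Let $T$ be their span. If
  $\rho\ge\delta_2rn$, use Lemma~\ref{lem:quad}.

  Otherwise leave only $U\times\Omega$ free. We have
  $2^{-e}/\ell_w\equiv\pm1/y\bmod4$, and a symmetric form modulo $4$
  depends only on its argument modulo $2$. So, after multiplication by
  $2^{-e}y$, the term of $w$ in $\Phi-\Phi'$ is
  \begin{equation}\label{eq:lin}
    \pm\xi^T\cA\xi\pm\xi^T\cA'\xi+2\xi^TG'(\delta_w+f_w)
    +\text{constant}\pmod4,
  \end{equation}
  where $f_w$ is the part outside $U$ of column $w$ of $B$. Factor out
  the group generated by the diagonal entries of $\cA$ and $\cA'$, by
  twice the entries of $G-G'$ in $U\times U$, and by twice the entries
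  of $G'$ in the columns $U'\setminus U$. Its order is at most
  $2^{4n+\rho+sn}$, and what remains of~\eqref{eq:lin} is the linear
  function $2\xi^TG\delta_w$. So the probability is at most
  $2^{4n+\rho+sn-\dim[T]}$.
\end{proof}

The factor $2^{Cn}$ can be avoided when $\Delta$ has small support.

\begin{prop}\label{prop:local}
  For $r_0$ and $\eta>0$ there is $\gamma>0$ such that, with
  probability at least $1-\eta-o(1)$, the graph $A$ has no mate
  $A\oplus\Delta$ with $\Delta\ne0$ of rank at most $r_0$ and supported
  on at most $\gamma n$ vertices.
\end{prop}
\begin{proof}
  Assume that the clusters of levels $9$, $10$ and $22$ are rich. Let
  $Y$ be the support, so that $d'=d$ outside $Y$. Given $a$, there are
  $2^{o_\gamma(1)n}$ choices for $Y$, $\Delta$ and $a'$. For each we
  exhibit a necessary condition of probability at most $2^{-cn}$ that
  involves only edges meeting $Y$ or lying in one cluster of level $6$.
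  Then~\eqref{eq:indep} completes the proof. In each case $T$ is a line
  with small support, so $\|T\|=1$, and by Lemma~\ref{lem:expand} we
  may assume $\dim[T]\ge cn$.

  If $a\not\equiv a'\bmod2^{22}$, argue as in Case 1 at level $22$. If
  not, but $\Delta$ has an edge inside a cluster of level $9$, argue as
  in Case 2, with $s=0$. In both cases we use Lemma~\ref{lem:quad} with
  $e=e'=2$. By~\eqref{eq:Phi}, $\Phi$ modulo $16$ involves only
  vertices at distance at most $3$.

  Otherwise choose an edge $uw$ of $\Delta$ maximizing
  $j=v_2(a_u-a_w)\le8$. Let $U$ be the cluster of $u$ of level $10$, so
  $w$ is at distance $e=10-j\ge2$. We may take $a'=a$. Every edge of
  $\Delta$ has an end at distance at least $e$. So a term
  of~\eqref{eq:Phi} that contributes to $\Phi-\Phi'$ modulo $2^{e+2}$
  involves one vertex of $Y$ and otherwise only the cluster of level
  $9$. On that cluster $A=B$. Taking $\Omega=\{w\}$ we therefore have
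  $\cA\equiv\cA'\bmod4$, and~\eqref{eq:lin} is $2\xi^TG\delta_w$ plus a
  constant. It takes a given value with probability at most
  $2^{-\dim[T]}$, where $T=\langle\delta_w\rangle$.
\end{proof}

\section{Vertices of Large Weight}\label{sec:heavy}
Proposition~\ref{prop:rank} gains less than $n$ bits per unit of rank,
so it cannot by itself exclude rows that change in many places. We show
that such a row would have to be close to another row of $A$.

\begin{lem}\label{lem:cols}
  For $\theta>0$ there is $c>0$, and for $\eta'>0$ there is then
  $\kappa>0$, with the following property. Let $p$ be a fixed odd
  prime, $m\to\infty$ and $t=o(m)$. Let $f\ge\eta't$ be a positive
  integer, and $t-cf\le t_0\le t$. Let $W,W'$ be diagonal matrices over
  $\F_p$ of sizes $t_0,t$, with $W$ invertible, and let $K$ be an
  affine space of symmetric matrices of dimension at most $\kappa m^2$.
  Let $X$ be uniform in $\{\pm1\}^{m\times t_0}$. Then, with
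  probability at least $1-2^{-cfm}$, there is no
  $X'\in\{\pm1\}^{m\times t}$ with
  $$XWX^T-X'W'X'^T\in K$$
  such that $f$ columns of $X$ differ in at least $\theta m$ places
  from every column of $X'$ and from its negative.
\end{lem}
\begin{proof}
  Otherwise let $X$ be uniform on the exceptional event, and $X'$ a
  function of $X$; then $H(X)\ge(t_0-cf)m$. Implied constants are
  absolute in this proof. Put $\alpha=c\eta'$. Choose a random set
  $R_0$ of $j$ rows and two further random rows $u,v$. Let $X_0,X_0'$
  be the rows in $R_0$, and $x_u,x'_u$ the rows $u$.

  Consider the differences of elements of $K$ that vanish on
  $R_0\times R_0$, and let $K_u\le\F_p^{R_0}$ be the space of their
  columns $u$. Adding $u$ to $R_0$ raises the dimension of the
  restriction of $K$ by at least $\dim K_u$. So we may choose
  $j\in[\alpha m/2,\alpha m]$ with $\Ex\dim K_u=O(\kappa m/\alpha)$.
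  For small $\kappa$, we then have $\dim(K_u+K_v)\le j/2$ outside an
  event of probability $\alpha$. That event contributes $O(\alpha
  t)=O(cf)$ to the means below, and we ignore it.

  Given $X_0,X'_0$, each of $(x_u,x_u')$ and $(x_v,x'_v)$ lies in a
  fixed translate of
  $$\mathcal V=\{(x,x'):X_0Wx-X'_0W'x'\in K_u+K_v\}.$$
  Let $d=t_0-H(x_u)$ for this conditional law. By subadditivity
  $\Ex d=O(cf)$. Let $k=\dim\{x:(x,0)\in\mathcal V\}$. For uniform
  $X_0$, Odlyzko's lemma gives
  $\Prob(k\ge i)\le p^{it}2^{-ij/2}\le2^{-ij/4}$. Our $X_0$ has mean
  entropy at least $(t_0-cf)j$, so $\Ex k=O(cf)$.

  On $\mathcal V$ we may write $x=Q\tilde x$, where $\tilde x$ consists
  of $x'$ and $k$ coordinates of $x$. Choose a maximal set $E$ of rows
  of $Q$ for which there are disjoint sets $I_1,I_2$ of columns with
  $Q[E,I_1]$ and $Q[E,I_2]$ invertible. An affine image of
  $\{\pm1\}^E$ under a bijection has additive energy $6^{|E|}$. By
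  Cauchy--Schwarz, for uniform $\tilde x$, the $E$-coordinates of
  $Q\tilde x$ lie in a given translate of $\{\pm1\}^E$ with probability
  at most $(\sqrt3/2)^{|E|}$. Hence $t_0-d\le t+k-|E|/5$, and
  $\Ex|E|=O(cf)$.

  Reduce any other row of $Q$ by the rows $E$ so that it vanishes on
  $I_1$, and separately so that it vanishes on $I_2$. By maximality,
  one of the two results has at most one nonzero entry outside
  $I_1\cup I_2$. Let $\zeta$ consist of the $E$-coordinates of $x$, the
  $(I_1\cup I_2)$-coordinates of $\tilde x$, and the $k$ chosen
  coordinates. We have shown that
  $x_{uw}=\lambda_wx'_{u,\sigma(w)}+g_w(\zeta)$, where $\lambda_w$ and
  $\sigma(w)$ depend only on $\mathcal V$. If $\zeta$ does not
  determine $x_{uw}$, then $\lambda_w=\pm1$ and $g_w(\zeta)=0$. The
  mean number of coordinates that $\zeta$ determines is at most
  $d+3|E|+k$. So one signed map $(\lambda,\sigma)$ predicts $x_u$ from
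  $x'_u$, and $x_v$ from $x'_v$, with $O(cf)$ errors on average.

  This map is nearly determined by the conditional law of row $v$
  alone. Indeed $H(x'_v)\ge H(x_v)-k$. So on average only $O(cf)$
  coordinates of $x'_v$ agree up to sign with another one with
  probability at least $0.98$, and only $O(cf)$ coordinates of $x_v$
  agree with one of these with probability at least $0.99$. Every other
  coordinate of $x_v$ has at most one signed predictor that is right
  with probability at least $0.99$.

  Hence a signed map depending only on $R_0,X_0,X_0',v$ predicts the
  random row $u$ with $O(cf)$ errors on average, and so predicts $X$
  from $X'$ with $O(cfm)$ errors. But every signed map makes at least
  $f\theta m$ errors. This is absurd for $c\ll\theta$.
\end{proof}

Call a graph \emph{typical} if it has no nontrivial automorphism and
any two rows of its Seidel matrix have inner product at most $n/10$ in
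absolute value. Almost all graphs are typical.

\begin{prop}\label{prop:heavy}
  Fix $0<\theta<1/10$ and $\eta>0$. Consider the reduced pairs of mates
  $A,B$ with $B$ typical and $|\Delta^\circ|=o(n^2)$, and the sets $J$
  of $t=o(n)$ vertices. Each of the following holds for all of them,
  outside a set of $A$ of probability $\eta+o(1)$.
  \begin{enumerate}
  \item Fix $\varphi,\eta'>0$. If all vertices outside $J$ have weight
    at most $\varphi n$, and $\Delta^\circ+\iota I$ has rank $r$ over
    $\F_2$, then at most $C(\theta)\psi(\varphi)r+\eta't+C'$ vertices
    of $J$ have weight more than $\theta n$. Here $C(\theta)$ depends
    only on $\theta$, and $C'$ is independent of $n$.
  \item Fix $K,r_0$, and then a small enough $\gamma>0$. Suppose that
    $t\le K$, $J\subset Y$ and $|Y|\le\gamma n$; that $\iota=0$,
    $\epsilon=1$ outside $J$, and $d'=d$ outside $Y$; and that
    $A\oplus B$ has rank at most $r_0$, with each of its edges meeting
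    $J$ or lying in $Y$. Then no vertex of $J$ has weight more than
    $\theta n$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Put $\theta_1=\theta/50$, and let $c$ be given by
  Lemma~\ref{lem:cols} for $\theta_1$. In (1) put $Y=J$. We choose a
  positive integer $f\ge\eta''t$ below, where $\eta''=\theta_1\eta'/10$
  in (1) and $\eta''=1/K$ in (2). Take a large prime $p$, and assume
  that all but $p^{3/4}$ of its clusters are good.

  There are $2^{o(n^2)}$ possible graphs $A\oplus B$. So by
  Lemma~\ref{lem:rho}, a.a.s.\ every cluster admits a vertex
  $w\notin Y$ with $\rho_w=o(n^2)$ and weight $o(n)$. Hence for some
  $\lambda\ne0$ the map $E\mapsto\cL(E)-\lambda\cL'(\epsilon E\epsilon)$
  has rank $o(n^2)$. In (2) we have $\lambda=1$. By~\eqref{eq:gram},
  for a good cluster $U$ the restriction of
  $\Gamma-\lambda^{-1}\epsilon\Gamma'\epsilon$ to $U_0=U\setminus Y$
  lies in an affine space of dimension $O(p^{-1/2})|U|^2$, determined
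  by $\epsilon$ and the data in~\eqref{eq:gram}.

  Fix the following \emph{guess}: $J$, $Y$, $\epsilon$, $\iota$, the
  graph $\Delta^\circ$ outside $J$, the residues of $d,d'$ modulo
  $p^3$, and the at most $2tn/p$ entries of $B$ that meet $J$ and lie
  in a cluster of $B$. Condition on all entries of $A$ except those
  joining $U_0$ to $J\setminus U$, for the various $U$. Let $X$ and $X'$
  be the blocks of $S$ on $U_0\times(J\setminus U)$ and of $\tilde S$ on
  $U_0\times J$. Passing from adjacency to Seidel columns changes Gram
  matrices only by a factor $4$ and by terms $\one v^T+v\one^T$ and
  $\epsilon\one v^T+v\one^T\epsilon$. The columns outside $J$ contribute
  a fixed matrix. So $X,X'$ satisfy a relation as in
  Lemma~\ref{lem:cols}, and the matrices $X$ of different clusters are
  independent.

  At most $1/(c\eta'')$ clusters contain more than $cf$ vertices of
  $J$. Among the other good clusters, the probability that more than
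  $\theta_1p$ violate the conclusion of Lemma~\ref{lem:cols} is at most
  $2^p2^{-c\theta_1fn/2}$.

  We sum over the guesses. A symmetric matrix is determined by a basis
  of its rows and their indices. So in (1) there are at most
  $2^{(2\psi(\varphi)r+3t/p+7\log p)n}$ guesses, and we take $f$ to be
  the ceiling of $\eta''t+C_1(\theta)(\psi(\varphi)r+\log p)$. In (2)
  we take $f=1$. The columns outside $Y$ cancel on $U_0$, so the
  relation involves only edges that meet $Y$ or lie in a cluster.
  By~\eqref{eq:indep}, the sum over all guesses then costs only
  $2^{(o_\gamma(1)+3K/p)n}$. In both cases the total probability is
  $o(1)$, for $p$ large and $\gamma$ small.

  Write $\sigma_w,\tilde\sigma_w$ for the columns of $S,\tilde S$. The
  $\sigma_w$ are nearly orthogonal on each cluster, so distinct ones
  cannot be close to the same $\pm\tilde\sigma_j$. Thus in all but
  $2\theta_1p$ clusters, all but $2(f-1)$ of the $\tilde\sigma_j$,
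  $j\in J$, are within $2\theta_1|U|$ of some $\pm\sigma_w$. So all but
  $2(f-1)/\theta_1$ of them are within $(5\theta_1+o(1))n$ of a vector
  that equals some $\pm\sigma_w$ on each cluster.

  Repeat this with a second prime $p'$. For all but $4(f-1)/\theta_1$
  vertices $j\in J$ we get two such vectors, differing in at most
  $11\theta_1n$ places. On a residue class modulo $pp'$ where they use
  different signed columns, they differ in about half of the places or
  more. So this happens on at most a proportion $23\theta_1$ of the
  classes. It follows that $\tilde\sigma_j$ is within $\theta n$ of a
  single $\pm\sigma_w$.

  If $w\ne j$, then $j$ and $w$ both have weight at least
  $(0.45-\theta)n-O(1)$, because $A$ and $B$ have nearly orthogonal
  rows. Exchanging their labels in $B$ and choosing
  $\epsilon_j,\epsilon_w$ anew makes their weights at most
  $\theta n+O(1)$ and $n/2+O(1)$. This is impossible in a reduced pair.
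  So $w=j$, the sign is $+$ for the same reason, and $j$ has weight at
  most $\theta n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Suppose that the theorem fails. Sort the isomorphism types of typical
graphs by zeta function. The classes containing just one such type, and
also some atypical graph, are no more numerous than the atypical types,
so they are negligible. Permute cyclically the types in each class
containing at least two. For infinitely many $n$ this gives a set $\cS$
of probability at least some $\delta>0$, and an injection $\beta$
assigning to each $A\in\cS$ a typical mate not isomorphic to $A$.

We discard from $\cS$ the exceptional sets of the results used below,
choosing their parameters $\eta$ with sum less than $\delta/2$. Take
any remaining $A$, and reduce the pair $A,B=\beta(A)$. By
Corollary~\ref{cor:close}, $|\Delta^\circ|=o(n^2)$. Put
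$\Delta=A\oplus B$, and let $r$ be the rank of $\Delta^\circ+\iota I$
over $\F_2$. The rank of $\Delta$ differs from $r$ by at most $2$.

\emph{The rank is bounded.} Let $c$ be the constant of
Proposition~\ref{prop:rank} for $k=10$, and choose $\theta_0$ with
$\psi(\theta_0)\le c/8$. If fewer than $cr/4$ vertices have weight more
than $\theta_0n$, a basis of rows leaves at most
$2^{n+1}(2n)^r2^{crn/2}$ possibilities for $\Delta$. So by that
proposition, if $r$ exceeds a constant, at least $cr/4$ vertices have
weight more than $\theta_0n$.

Choose $\varphi<\theta_0$ with $C(\theta_0)\psi(\varphi)\le c/16$, and
let $J$ be the set of vertices of weight more than $\varphi n$.
Proposition~\ref{prop:heavy}(1) with $\theta=\varphi$ and $\eta'=1/2$
gives $|J|\le K_0(r+1)$ for a constant $K_0$. With $\theta=\theta_0$
and $\eta'=c/(16K_0)$, it gives $cr/4\le cr/8+O(1)$. Hence $\Delta$ has
rank at most a constant $r_0$.

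\emph{The support is small.} Call two vertices of the same \emph{type}
if their rows in $\Delta$ agree; there are at most $2^{r_0}$ types. If
$Z$ is the neighbourhood in $\Delta$ of the type of $u$, then
$d'_u-d_u=\sum_{w\in Z}S_{uw}$.

For $\gamma>0$ there are $K$ and $k\ge10$, with $2^k>2K$, such that the
following hold a.a.s. If $|Z|\ge K$, the sum $\sum_{w\in Z}S_{uw}$ is
divisible by $2^k$ for fewer than $\gamma n/2$ vertices $u$. If
$1\le|Z|<K$, it is nonzero for at least $n/3$ vertices. For the first
claim, expose last the entries in $K$ columns of $Z$; the union bound
is $4^n(C/\sqrt K)^{\gamma n/3}$. The second is a Chernoff bound.

Choose constants $\gamma_1\gg\gamma_2\gg\cdots\gg\gamma_{2^{r_0}+2}$,
with $\gamma_1$ small enough for Proposition~\ref{prop:local}, and each
small enough for the uses of the preceding one below. For some $i$, no
type has size in $(\gamma_{i+1}n,\gamma_in]$. Call the types larger
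than this interval \emph{big}, and take $K,k$ for $\gamma=\gamma_i$.
There are $2^{O(n)}$ possible $\Delta$, so by
Proposition~\ref{prop:rank} only $O(1)$ vertices have
$d'_u\not\equiv d_u\bmod2^k$. Hence every big type has $|Z|<K$.

Let $J$ now be the union of these neighbourhoods. Let $Y$ consist of
$J$, the other types, and the $O(1)$ vertices just mentioned. Then
$d'=d$ outside $Y$, and each edge of $\Delta$ meets $J$ or lies in $Y$.
As $|\Delta^\circ|=o(n^2)$, we have $\iota=0$, and we may assume
$\epsilon_u=1$ for all but $|Y|+o(n)$ vertices. A vertex outside $J$
with $\epsilon_u=-1$ would have weight more than $n/2$, which is
impossible in a reduced pair. So Proposition~\ref{prop:heavy}(2)
applies with $\theta=\gamma_i/2$, and all vertices of $J$ have weight
at most $\gamma_in/2$.

Each $j\in J$ is joined in $\Delta$ to a whole big type, so
$\epsilon_j=-1$. Then $j$ is joined in $\Delta$ to all but
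$\gamma_in/2+O(1)$ vertices, hence to every big type. So $Z=J$ for each
big type, and $\sum_{w\in J}S_{uw}=0$ for all $u\notin Y$. This forces
$J=\emptyset$.

Thus $\Delta$ is supported on $Y$, and $\Delta=0$ by
Proposition~\ref{prop:local}. So $\beta(A)$ is isomorphic to $A$, a
contradiction.\qed

\section{Further Work}
The proof uses $\chi_A$ along many different lines of the
$(x,y)$-plane, and gives nothing for a single rational line.

\begin{problem}
  Is there a rational $\alpha$ such that almost all graphs are
  determined by the spectrum of $A+\alpha D$? Are they determined by
  the Ihara zeta function $\zeta(0,t)$?
\end{problem}
The case $\alpha=0$ is Haemers's conjecture.

We have not obtained a useful rate of convergence in
Theorem~\ref{thm:main}. Durfee and Martin also conjecture that $\zeta$
determines almost all of the graphs that are \emph{not} determined by
their spectrum, and this remains open.

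\begin{problem}
  Is the proportion of graphs with a non-isomorphic mate
  $2^{-n+o(n)}$? Can a random graph be recovered from $\zeta$ in
  polynomial time?
\end{problem}

\end{document}
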